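\documentclass[twoside,a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{corollary}[subsection]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}
\newtheorem{example}[subsection]{Example}

\newcommand{\mF}{\mathbb F}
\newcommand{\mG}{\mathbb G}
\newcommand{\mS}{\mathbb S}
\newcommand{\mZ}{\mathbb Z}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\unit}{\mathbf 1}
\newcommand{\Sp}{\mathrm{Sp}}
\DeclareMathOperator{\gl}{gl}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\pic}{pic}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\End}{End}
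\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\map}{map}
\DeclareMathOperator{\nat}{nat}
\DeclareMathOperator{\Gal}{Gal}

\begin{document}
\title[Exotic Picard groups and a truncated logarithm]{Exotic Picard groups
and a truncated logarithm for spectra of units}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the exotic part $\kappa_n$ of the Picard group of $K(n)$-local
spectra is isomorphic to the torsion subgroup of $\pi_{-1}L_{K(n)}\mS$
whenever $p-1$ does not divide $n$ and $n^2\leq 2p(p-1)$. This includes all
primes $p>n+1$. The isomorphism preserves the descent filtration.

The main ingredient is a truncated logarithm on the level of spectra. For an
$E_\infty$ ring $R$ in which $(p-1)!$ is invertible, it is a natural
equivalence between the truncations of $\gl_1R$ and of $R$ to the degrees
$[c,pc-1]$. This range is optimal for every even $c$.
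\end{abstract}
\maketitle

\section{Introduction}
The Picard group $\Pic_n$ of the category of $K(n)$-local spectra at a prime
$p$ was first studied by Hopkins, Mahowald, and Sadofsky~\cite{HoMaSa}.
Completed Morava $E$-homology maps it to a Picard group of Morava modules,
which has been computed at all heights and primes by Barthel, Schlank,
Stapleton, and Weinstein~\cite{BSSW}. The kernel of this map is the
\emph{exotic} Picard group
\[
\kappa_n=\{X\in\Pic_n \mid E^\vee_*X\cong E_* \text{ as Morava modules}\}.
\]
Here $E$ is Morava $E$-theory of height $n\geq 1$, and
$E^\vee_*X=\pi_*L_{K(n)}(E\wedge X)$ carries an action of the extended Morava
stabilizer group $\mG_n$.

Much less is known about $\kappa_n$. It vanishes if $p-1\nmid n$ and
$n^2\leq 2p-2$, and it is $\mZ/2$ for $n=1$ and $p=2$~\cite{HoMaSa}. At height
two it has been determined by Goerss, Henn, Mahowald, and Rezk for
$p=3$~\cite{GHMR} and by Beaudry, Bobkova, Goerss, Henn, Pham, and Stojanoska
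for $p=2$~\cite{BBGHPS}. In general there is a descent spectral
sequence~\cite{Heard,Mor} which filters $\kappa_n$ by subquotients of the
continuous cohomology groups
\begin{equation}\label{eq:diagonal}
H^{t+1}_c(\mG_n;E_t),\qquad t=2p-2,\ 2(2p-2),\ 3(2p-2),\ \dots
\end{equation}
Culver and Zhang~\cite{CZ} study the first of these groups, and Bobkova et
al.~\cite{BLLLSZ} bound the length of the filtration at height $p-1$. When
several of the groups~\eqref{eq:diagonal} contribute, one faces both
differentials and extension problems.

\subsection{Exotic invertible spectra and the \texorpdfstring{$(-1)$}{(-1)}-stem}
The groups~\eqref{eq:diagonal} also occur in the descent spectral sequence for
the homotopy groups of the $K(n)$-local sphere, where they contribute to
$\pi_{-1}L_{K(n)}\mS$. This raises the question whether $\kappa_n$ can be
read off from that homotopy group. We show that it can, for heights up to
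about $\sqrt2\,p$ that are not divisible by $p-1$.

\begin{theorem}\label{thm:kappa}
Suppose that $p-1$ does not divide $n$ and that $n^2\leq 2p(p-1)$. Then there
is an isomorphism of abelian groups
\[
\kappa_n\xrightarrow{\ \cong\ }
\bigl(\pi_{-1}L_{K(n)}\mS\bigr)_{\mathrm{tors}}
\]
onto the torsion subgroup. It identifies the descent filtrations, and
corresponding elements are detected by the same classes in the
groups~\eqref{eq:diagonal}.
\end{theorem}

The hypotheses hold whenever $p>n+1$. They also hold in some cases with
$n\geq p$, such as $n=p$ for every odd prime. If $n^2\leq 4p-4$, then only the
first of the groups~\eqref{eq:diagonal} lies within the cohomological
dimension, and the comparison follows from sparseness. In the range of the
theorem, up to $p-1$ of them do.

Some hypothesis is necessary: for $n=1$ and $p=2$, the group
$\pi_{-1}L_{K(1)}\mS\cong\mZ_2$ is torsion free while $\kappa_1\neq0$. We
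make no claim about other heights outside the stated range, and we do not
compute the two groups that the theorem identifies. The theorem does transfer
information between them. For example, the finite generation of
$\pi_{-1}L_{K(n)}\mS$ over $\mZ_p$, proved in the recent
preprint~\cite{OpenAI}, shows that $\kappa_n$ is finite in our range. That
preprint is not used in the proofs below.

\subsection{A truncated logarithm}
The descent spectral sequence for a Picard group is built from spectra of
units. For an $E_\infty$ ring $R$, the spectrum of units
$\gl_1R$~\cite{May,ABGHR} has the same homotopy groups as $R$ in positive
degrees, but usually different $k$-invariants. Mathew and
Stojanoska~\cite[\S5]{MS} use the Freudenthal suspension theorem to identify
the two spectra in the degrees $[c,2c-1]$.

In algebra, the truncated series for $\log(1+x)$ identifies $1+I$ with $I$ for
any ideal with $I^p=0$, provided that $(p-1)!$ is invertible. Guided by this,
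Heard, Mathew, and Stojanoska~\cite[\S1.2]{HeMaSt} compare the Picard and the
additive spectral sequence of a finite Galois extension in a longer range, for
the differentials that leave the diagonal computing the Picard group. The next
theorem provides an equivalence of spectra in the corresponding range. To our
knowledge, such an equivalence has not been constructed before.

\begin{theorem}\label{thm:log}
Let $c,r\geq1$. For $E_\infty$ rings $R$ such that $r!$ is invertible in
$\pi_0R$, there is an equivalence of spectra
\[
\log\colon\tau_{[c,(r+1)c-1]}\gl_1R\xrightarrow{\ \simeq\ }
\tau_{[c,(r+1)c-1]}R
\]
that is natural in $R$ and induces the standard identification on homotopy
groups.
\end{theorem}

For $p$-local $R$ one may take $r=p-1$, and the range becomes $[c,pc-1]$. It
cannot be enlarged if $c$ is even or $p=2$; see Example~\ref{ex:sharp}. The
theorem extends the comparison of differentials in~\cite{HeMaSt} to all
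cohomological degrees and all cosimplicial $E_\infty$ rings
(Corollary~\ref{cor:differentials}). It also compares extensions, and this
is what gives an isomorphism of groups in Theorem~\ref{thm:kappa}.

As with the equivalence of~\cite{MS} and Rezk's $K(n)$-local
logarithm~\cite{Rezk}, we obtain $\log$ by turning the map of spaces
$u\mapsto u-1$ into a map of spectra. For this we use that the first $r$
stages of the Goodwillie tower of $\Sigma^\infty\Omega^\infty$ split when $r!$
is invertible. Splittings of this kind are due to McCarthy~\cite{McCarthy} and
Kuhn~\cite{Kuhn-Tate}.

Applied to $E$ with $c=2$, Theorem~\ref{thm:log} only reaches degree $2p-1$.
We therefore descend along the homotopy fixed points of $E$ for the central
subgroup $\mu_{p-1}\subset\mG_n$. The resulting cosimplicial ring has homotopy
only in degrees divisible by $2p-2$. So we may take $c=2p-2$, and a single
application of the logarithm covers all degrees that contribute to $\kappa_n$.

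\subsection{Organization}
Section~\ref{sec:loop} explains how maps between infinite loop spaces give rise
to maps of truncated spectra. In Section~\ref{sec:log} we apply this to units
and prove Theorem~\ref{thm:log}. Section~\ref{sec:descent} derives a comparison
of Picard groups and homotopy groups for descendable algebras, and
Section~\ref{sec:Kn} verifies its hypotheses for the $K(n)$-local sphere in
order to prove Theorem~\ref{thm:kappa}.

\subsection{Conventions}
We work with $\infty$-categories, and \emph{natural} refers to natural
transformations of functors between them. Functor categories are formed in a
larger universe when necessary. A spectrum is \emph{$c$-connective} if its
homotopy groups vanish in degrees less than $c$, and
$\tau_{[a,b]}=\tau_{\leq b}\tau_{\geq a}$. Totalizations of cosimplicial
spectra are formed in the category $\Sp$ of all spectra. We write
$H^s(M^\bullet)$ for the cohomology of a cosimplicial abelian group.

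\section{Infinite loop spaces in a range}\label{sec:loop}
In this section we construct a section of the counit
$\Sigma^\infty\Omega^\infty X\to X$ in a range of degrees. We fix integers
$c,r\geq1$ and set
\[
m=(r+1)c-1.
\]
Let $\cD\subset\Sp$ be the full subcategory of $c$-connective spectra on whose
homotopy groups $r!$ acts invertibly, and let $\iota\colon\cD\to\Sp$ be the
inclusion. The category $\cD$ is closed under finite sums.

\subsection{The Goodwillie tower}
We use the following description of the Goodwillie tower of
$\Sigma^\infty\Omega^\infty$; see~\cite{AK} and~\cite{Kuhn-overview}. There is
a tower of functors $\dots\to P_2\to P_1$ from spectra to spectra, together
with compatible natural maps
$e_k\colon\Sigma^\infty\Omega^\infty X\to P_kX$, with these properties:
\begin{enumerate}[(i)]
\item $P_1X=X$, and $e_1$ is the counit.
\item For $k\geq2$, the fiber of $P_kX\to P_{k-1}X$ is naturally equivalent to
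$D_kX=(X^{\wedge k})_{h\Sigma_k}$.
\item If $X$ is $1$-connective, then
$\Sigma^\infty\Omega^\infty X\to\lim_kP_kX$ is an equivalence.
\end{enumerate}
For $X$ in $\cD$, the spectrum $D_kX$ is $kc$-connective. Hence the fiber of
$e_r$ is $(r+1)c$-connective, and we get a natural equivalence
\begin{equation}\label{eq:er}
\tau_{\leq m}(e_r)\colon\tau_{\leq m}\Sigma^\infty\Omega^\infty X
\xrightarrow{\ \simeq\ }\tau_{\leq m}P_rX.
\end{equation}

We write $\nat(F,G)$ for the spectrum of natural transformations between two
spectrum valued functors. The next lemma is a case of the splitting principle
of~\cite{McCarthy,Kuhn-Tate} that has a short direct proof.

\begin{lemma}\label{lem:nat}
For $2\leq k\leq r$, the spectrum $\nat(\iota,D_k|_{\cD})$ is zero.
\end{lemma}
\begin{proof}
Let $T\colon\cD^k\to\Sp$ be the $k$-fold smash product and let
$\Delta\colon\cD\to\cD^k$ be the diagonal. For $X$ in $\cD$, the order of
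$\Sigma_k$ acts invertibly on $X^{\wedge k}$. So the norm map is a natural
equivalence $D_kX\simeq(X^{\wedge k})^{h\Sigma_k}$, and
\[
\nat(\iota,D_k|_{\cD})\simeq\nat(\iota,T\Delta)^{h\Sigma_k}.
\]
It suffices to see that $\nat(\iota,T\Delta)$ is zero.

If a functor $L$ is left adjoint to $R$, then precomposition with $R$ is left
adjoint to precomposition with $L$. Now $\Delta$ is left adjoint to the direct
sum functor $\oplus\colon\cD^k\to\cD$. Moreover, the functor
$\mathrm{in}_i\colon\cD\to\cD^k$ that puts $X$ in the $i$th entry and zero in
the others is left adjoint to the projection $\mathrm{pr}_i$. Since
$\iota\circ\oplus\simeq\bigoplus_i\iota\circ\mathrm{pr}_i$, we obtain
\[
\nat(\iota,T\Delta)\simeq\nat(\iota\circ\oplus,T)
\simeq\prod_{i=1}^k\nat(\iota\circ\mathrm{pr}_i,T)
\simeq\prod_{i=1}^k\nat(\iota,T\circ\mathrm{in}_i).
\]
Each $T\circ\mathrm{in}_i$ is zero because $k\geq2$.
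\end{proof}

For $j\geq 1$, let
$h\colon\pi_jX=\pi_j\Omega^\infty X\to\pi_j\Sigma^\infty\Omega^\infty X$ be the
stabilization homomorphism.

\begin{proposition}\label{prop:section}
On $\cD$, the projection $P_rX\to X$ has a natural section $\sigma$, unique up
to contractible choice. On homotopy groups it satisfies
$\sigma_*=(e_r)_*\circ h$.
\end{proposition}
\begin{proof}
By Lemma~\ref{lem:nat} and induction on the stages of the tower, the map
$\nat(\iota,P_r|_{\cD})\to\nat(\iota,\iota)$ is an equivalence. This gives the
first claim.

For the second claim let $x\in\pi_jX$ with $j\geq c$. Then $x$ is the image of
the fundamental class under a map $\Sigma^j\mS[1/r!]\to X$ in $\cD$. Both sides
of the asserted equation are natural, so we may assume
$X=\Sigma^j\mS[1/r!]$. In this case the fiber of $P_rX\to X$ is
$2j$-connective. As $2j>j$, the map $\pi_jP_rX\to\pi_jX$ is injective. It sends
$\sigma_*(x)$ to $x$ because $\sigma$ is a section. It sends $(e_r)_*h(x)$ to
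$(e_1)_*h(x)$, which equals $x$ by the triangle identity.
\end{proof}

\subsection{From maps of spaces to maps of spectra}
We now combine $\sigma$ with the inverse of~\eqref{eq:er}.

\begin{definition}\label{def:L}
Let $X$ be in $\cD$, let $Y$ be a spectrum, and let
$f\colon\Omega^\infty X\to\Omega^\infty Y$ be a map of pointed spaces with
adjoint $f^\sharp\colon\Sigma^\infty\Omega^\infty X\to Y$. We define $L(f)$ to
be the composite
\[
\tau_{\leq m}X\xrightarrow{\ \sigma\ }\tau_{\leq m}P_rX
\xrightarrow{\ e_r^{-1}\ }\tau_{\leq m}\Sigma^\infty\Omega^\infty X
\xrightarrow{\ f^\sharp\ }\tau_{\leq m}Y.
\]
\end{definition}

\begin{proposition}\label{prop:L}
The map of spectra $L(f)$ is natural in the triple $(X,Y,f)$, and
$\pi_jL(f)=\pi_j(f)$ for $c\leq j\leq m$.
\end{proposition}
\begin{proof}
Each of the three maps in Definition~\ref{def:L} is natural. By
Proposition~\ref{prop:section}, the composite of the first two induces $h$ on
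$\pi_j$. By adjunction, $f^\sharp_*\circ h=\pi_j(f)$.
\end{proof}

\section{The truncated logarithm}\label{sec:log}
Let $R$ be an $E_\infty$ ring. The space $\GL_1R=\Omega^\infty\gl_1R$ is the
union of the invertible path components of $\Omega^\infty R$, with basepoint
$1$. Using the additive structure of $\Omega^\infty R$, we get a natural map of
pointed spaces
\begin{equation}\label{eq:shift}
(\GL_1R,1)\to(\Omega^\infty R,0),\qquad u\mapsto u-1.
\end{equation}
It induces the standard identification $\pi_j\gl_1R\cong\pi_jR$ for $j\geq1$.

\begin{proof}[Proof of Theorem~\ref{thm:log}]
Since $r!$ is invertible in $\pi_0R$, the spectrum $X=\tau_{\geq c}\gl_1R$ lies
in $\cD$. Let $f\colon\Omega^\infty X\to\Omega^\infty R$ be the composite of
$\Omega^\infty X\to\GL_1R$ with~\eqref{eq:shift}. The triple $(X,R,f)$ is
functorial in $R$. By Proposition~\ref{prop:L},
\[
L(f)\colon\tau_{[c,m]}\gl_1R\to\tau_{\leq m}R
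\]
is natural in $R$ and induces the standard identification on $\pi_j$ for
$c\leq j\leq m$. So $\log=\tau_{\geq c}L(f)$ is an equivalence with the
required properties.
\end{proof}

The next example shows that the range is sharp, even if one gives up
naturality.

\begin{example}\label{ex:sharp}
Let $r=p-1$ for a prime $p$, and suppose that $c$ is even or $p=2$. Let $R$ be
the $E_\infty$ algebra over $H\mF_p$ associated with the graded commutative
ring $\mF_p[x]/(x^{p+1})$, where $|x|=c$. Then $\tau_{[c,pc]}R$ is an
$H\mF_p$-module, so multiplication by $p$ on it is null.

On the other hand, $\tau_{[c,pc]}\gl_1R=\tau_{\geq1}\gl_1R$ represents the
multiplicative group $1+\widetilde R^0(Z)$ on connected pointed spaces $Z$.
Let $Z=\mathbb{CP}^\infty$ if $p$ is odd and $Z=\mathbb{RP}^\infty$ if $p=2$,
and let $a\in H^c(Z;\mF_p)$ be nonzero. Then
\[
(1+ax)^p=1+a^px^p\neq1.
\]
Hence $\tau_{[c,pc]}\gl_1R$ and $\tau_{[c,pc]}R$ are not equivalent.
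\end{example}

\subsection{Cosimplicial rings}
For a cosimplicial spectrum $Y^\bullet$ we have
\begin{equation}\label{eq:layer}
\pi_j\Tot\tau_{[t,t]}Y^\bullet\cong H^{t-j}(\pi_tY^\bullet).
\end{equation}
So the Postnikov filtration of $Y^\bullet$ gives rise to a spectral sequence
with $E_2^{s,t}=H^s(\pi_tY^\bullet)$, the \emph{descent spectral sequence}. We
regard its differential $d_j$ as an additive relation from $E_2^{s,t}$ to
$E_2^{s+j,t+j-1}$. One evaluates it by lifting a class to
$\pi_{t-s}\Tot\tau_{[t,t+j-2]}Y^\bullet$ and applying the boundary map. Thus it
depends only on $\tau_{[t,t+j-1]}Y^\bullet$.

\begin{corollary}\label{cor:differentials}
Let $R^\bullet$ be a cosimplicial $E_\infty$ ring with $r!$ invertible in
$\pi_0R^0$. For all $s\geq0$, $t\geq1$, and $2\leq j\leq rt$, the differentials
$d_j$ on $E_2^{s,t}$ in the descent spectral sequences of $\gl_1R^\bullet$ and
$R^\bullet$ coincide.
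\end{corollary}
\begin{proof}
We have $t+j-1\leq(r+1)t-1$, so Theorem~\ref{thm:log} applies with $c=t$.
\end{proof}

To compare the totalizations themselves, we need the following estimate.

\begin{lemma}\label{lem:connectivity}
Let $Y^\bullet$ be a cosimplicial $b$-connective spectrum such that
$H^s(\pi_tY^\bullet)=0$ for all $s>d$ and all $t$. Then $\Tot Y^\bullet$ is
$(b-d)$-connective.
\end{lemma}
\begin{proof}
The spectrum $\Tot Y^\bullet$ is the limit of the tower
$\Tot\tau_{\leq t}Y^\bullet$, which is zero for $t<b$. By~\eqref{eq:layer}, the
fiber of the map from the $t$th stage to the previous one is
$(t-d)$-connective. So all stages are $(b-d)$-connective, and each homotopy
group is eventually constant along the tower. The claim follows from the
Milnor sequence.
\end{proof}

\section{Picard groups and descent}\label{sec:descent}
In this section we prove a general form of Theorem~\ref{thm:kappa}. Let
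$(\cC,\otimes,\unit)$ be a presentably symmetric monoidal stable
$\infty$-category. For an object $M$ of $\cC$, we write $\pi_jM$ for the
homotopy groups of the mapping spectrum $\map(\unit,M)$.

\subsection{Descendable algebras}
Let $A$ be a commutative algebra in $\cC$ that is \emph{descendable}, meaning
that the thick tensor ideal generated by $A$ is all of $\cC$. Then
$A\otimes-$ is conservative, and the canonical maps
\[
\unit\to\Tot A^{\otimes(\bullet+1)}\qquad\text{and}\qquad
\cC\to\Tot\Mod_{A^{\otimes(\bullet+1)}}(\cC)
\]
are equivalences~\cite[Propositions 3.19, 3.20, and 3.22]{Mathew}. We set
\[
R^\bullet=\map(\unit,A^{\otimes(\bullet+1)})\qquad\text{and}\qquad
Q^\bullet=\pic\bigl(\Mod_{A^{\otimes(\bullet+1)}}(\cC)\bigr),
\]
where $\pic$ denotes the connective spectrum of invertible objects. So
$R^\bullet$ is a cosimplicial $E_\infty$ ring with
$\pi_j\Tot R^\bullet\cong\pi_j\unit$, and
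$\tau_{\geq1}Q^\bullet\simeq\Sigma\gl_1R^\bullet$. As a functor to connective
spectra, $\pic$ preserves limits~\cite[Proposition 2.2.3]{MS}. Hence
$\Pic(\cC)\cong\pi_0\Tot Q^\bullet$.

\begin{definition}\label{def:kappa}
An \emph{invariant $A$-generator} of an invertible object $X$ is a class
$x\in\pi_0(A\otimes X)$ such that the induced map of $A$-modules
$A\to A\otimes X$ is an equivalence and the two cofaces of $x$ in
$\pi_0(A\otimes A\otimes X)$ agree. We let $\kappa(\cC,A)\subset\Pic(\cC)$ be
the subgroup of objects that admit an invariant $A$-generator.
\end{definition}

The next two lemmas express this group and its additive counterpart as homotopy
groups of totalizations.

\begin{lemma}\label{lem:multiplicative}
If $\pi_0\unit\to H^0(\pi_0R^\bullet)$ is surjective, then
\[
\pi_{-1}\Tot\tau_{\geq1}\gl_1R^\bullet\cong\pi_0\Tot\tau_{\geq2}Q^\bullet
\to\Pic(\cC)
\]
is injective with image $\kappa(\cC,A)$.
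\end{lemma}
\begin{proof}
We use the exact sequence
\begin{multline*}
\pi_1\Tot Q^\bullet\to\pi_1\Tot\tau_{\leq1}Q^\bullet\to
\pi_0\Tot\tau_{\geq2}Q^\bullet\\
\to\Pic(\cC)\to\pi_0\Tot\tau_{\leq1}Q^\bullet.
\end{multline*}
Its first map is $(\pi_0\unit)^\times\to H^0((\pi_0R^\bullet)^\times)$. By
assumption, an element of the target lifts to a map $\unit\to\unit$. This lift
becomes an equivalence after tensoring with $A$, so it is an equivalence. Thus
the first map is surjective, and the third map is injective.

It remains to identify the kernel of the last map. The space
$\Omega^\infty\tau_{\leq1}Q^k$ is the groupoid of invertible
$A^{\otimes(k+1)}$-modules and homotopy classes of equivalences. The
totalization of these groupoids is the groupoid of descent data. An isomorphism
of descent data is an isomorphism in cosimplicial degree $0$ that is compatible
with the gluing isomorphisms in degree $1$. So an isomorphism from the descent
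datum of $\unit$ to that of $X$ is precisely an invariant $A$-generator of $X$.
\end{proof}

Suppose now that $\pi_{-1}R^\bullet=0$. Then the cofiber of
$\tau_{[0,0]}R^\bullet\to\tau_{\leq0}R^\bullet$ is
$\tau_{\leq-2}R^\bullet$, whose totalization has homotopy only in degrees
$\leq-2$. Hence
\begin{equation}\label{eq:low}
\pi_{-s}\Tot\tau_{\leq0}R^\bullet\cong H^s(\pi_0R^\bullet)
\qquad\text{for }s=0,1,
\end{equation}
and we obtain an edge homomorphism
$\varepsilon\colon\pi_{-1}\unit\to H^1(\pi_0R^\bullet)$.

\begin{lemma}\label{lem:additive}
If $\pi_{-1}R^\bullet=0$ and $\pi_0\unit\to H^0(\pi_0R^\bullet)$ is surjective,
then $\pi_{-1}\Tot\tau_{\geq1}R^\bullet\to\pi_{-1}\unit$ is injective with image
$\ker(\varepsilon)$.
\end{lemma}
\begin{proof}
By~\eqref{eq:low}, the fiber sequence
$\tau_{\geq1}R^\bullet\to R^\bullet\to\tau_{\leq0}R^\bullet$ induces an exact
sequence
\[
\pi_0\unit\to H^0(\pi_0R^\bullet)\to\pi_{-1}\Tot\tau_{\geq1}R^\bullet
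\to\pi_{-1}\unit\xrightarrow{\ \varepsilon\ }H^1(\pi_0R^\bullet).\qedhere
\]
\end{proof}

\subsection{The comparison}\label{subsec:comparison}
Let $Y^\bullet$ be either $\gl_1R^\bullet$ or $R^\bullet$. The \emph{descent
filtrations} of $\kappa(\cC,A)$ and $\ker(\varepsilon)$ are given by the images
of the groups $\pi_{-1}\Tot\tau_{\geq t}Y^\bullet$ for $t\geq1$. An element is
\emph{detected} by $a\in H^{t+1}(\pi_tR^\bullet)$ if it has a lift to
$\pi_{-1}\Tot\tau_{\geq t}Y^\bullet$ whose image in
$\pi_{-1}\Tot\tau_{[t,t]}Y^\bullet$ is $a$.

\begin{theorem}\label{thm:descent}
Let $A$ be a descendable commutative algebra in $\cC$, and let $c,r\geq1$.
Assume the following.
\begin{enumerate}[(i)]
\item The integer $r!$ is invertible in $\pi_0\unit$.
\item $\pi_tR^\bullet=0$ for $t=-1$ and for $0<t<c$.
\item $H^s(\pi_tR^\bullet)=0$ for $s>(r+1)c$ and $t\geq1$.
\item The map $\pi_0\unit\to H^0(\pi_0R^\bullet)$ is surjective.
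\end{enumerate}
Then the truncated logarithm induces an isomorphism
$\kappa(\cC,A)\cong\ker(\varepsilon)$. It identifies the descent filtrations,
and corresponding elements are detected by the same classes.
\end{theorem}
\begin{proof}
Let $m=(r+1)c-1$ and let $Y^\bullet$ be either $\gl_1R^\bullet$ or $R^\bullet$.
In both cases $\pi_tY^\bullet\cong\pi_tR^\bullet$ for $t\geq1$. By (iii) and
Lemma~\ref{lem:connectivity}, the spectrum $\Tot\tau_{\geq m+1}Y^\bullet$ is
$0$-connective. In particular, its homotopy vanishes in degrees $-1$ and $-2$.
Therefore
\begin{equation}\label{eq:cut}
\pi_{-1}\Tot\tau_{\geq t}Y^\bullet\to\pi_{-1}\Tot\tau_{[t,m]}Y^\bullet
\end{equation}
is an isomorphism for $1\leq t\leq m$. For $t>m$, the source
of~\eqref{eq:cut} is zero by the same lemma.

By (ii) we have $\tau_{\geq1}Y^\bullet\simeq\tau_{\geq c}Y^\bullet$. By (i),
Theorem~\ref{thm:log} provides an equivalence of cosimplicial spectra
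$\tau_{[c,m]}\gl_1R^\bullet\simeq\tau_{[c,m]}R^\bullet$. Together with
Lemmas~\ref{lem:multiplicative} and~\ref{lem:additive}, this gives isomorphisms
\[
\kappa(\cC,A)\cong\pi_{-1}\Tot\tau_{[c,m]}\gl_1R^\bullet
\xrightarrow{\ \log\ }\pi_{-1}\Tot\tau_{[c,m]}R^\bullet
\cong\ker(\varepsilon).
\]
For $c\leq t\leq m$, applying $\tau_{\geq t}$ to $\log$ and
using~\eqref{eq:cut} shows that the filtrations correspond. The detecting
classes agree because $\log$ induces the standard identification on $\pi_t$.
\end{proof}

\section{The \texorpdfstring{$K(n)$}{K(n)}-local sphere}\label{sec:Kn}
We now apply Theorem~\ref{thm:descent} to the category $\cC$ of $K(n)$-local
spectra. In this section $\otimes$ is the $K(n)$-local smash product and
$\unit=L_{K(n)}\mS$.

\subsection{Morava \texorpdfstring{$E$}{E}-theory}\label{subsec:E}
Let $\Gamma$ be the Honda formal group of height $n$ over $k=\mF_{p^n}$. Its
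endomorphism ring $\mathcal O_n$ is free of rank $n^2$ over $\mZ_p$. We write
$S_n=\mathcal O_n^\times$ and $\mG=\mG_n=S_n\rtimes\Gal(k/\mF_p)$. The
coefficient ring of $E$ is
\[
E_*=W(k)[[u_1,\dots,u_{n-1}]][u^{\pm1}],\qquad |u|=-2.
\]
We need the following standard facts; see~\cite{BB} for a survey.
\begin{enumerate}[(a)]
\item The spectrum $E$ is a $K(n)$-local $E_\infty$ ring on which $\mG$ acts
through $E_\infty$ maps~\cite{GH}. An element $z$ of the central subgroup
$\mZ_p^\times$ acts on $E_{-2j}$ as multiplication by $z^j$.
\item Consider the maps $E^{\otimes(s+1)}\to E$ obtained by applying
$g_0\otimes\dots\otimes g_s$ and then multiplying. They identify
$\pi_tE^{\otimes(s+1)}$ with the group $\Map_c(\mG^{s+1},E_t)^{\mG}$ of
homogeneous continuous cochains, compatibly with the cosimplicial
structures~\cite{DH}. The action of $\mG$ on the $i$th tensor factor corresponds
to right translation in the $i$th variable.
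\item The algebra $E$ is descendable in $\cC$~\cite[Proposition 10.10]{Mathew}.
\item If $p-1\nmid n$, then $H^s_c(\mG;E_t)=0$ for $s>n^2$. Indeed, $S_n$ then
has $p$-cohomological dimension $n^2$, and
$H^s_c(S_n;E_t)\cong W(k)\otimes_{\mZ_p}H^s_c(\mG;E_t)$; see~\cite{BB}
and~\cite[\S1]{BG}.
\end{enumerate}

\subsection{A sparse resolution}
Let $\mu\subset\mZ_p^\times$ be the group of $(p-1)$st roots of unity. We set
$A=E^{h\mu}$ and $R^\bullet=A^{\otimes(\bullet+1)}$. Since the order of $\mu$
is invertible, $A$ is the retract of $E$ split off by the averaging idempotent.
It follows that
\begin{equation}\label{eq:invariants}
\pi_*(A^{\otimes(s+1)}\otimes X)\cong
\pi_*(E^{\otimes(s+1)}\otimes X)^{\mu^{s+1}}
\end{equation}
for every $X$ in $\cC$.

\begin{lemma}\label{lem:sparse}
The algebra $A$ is descendable, and $\pi_tR^\bullet=0$ unless $2p-2$ divides
$t$. The map $A\to E$ induces isomorphisms
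$H^s(\pi_tR^\bullet)\cong H^s_c(\mG;E_t)$ for all $s$ and $t$.
\end{lemma}
\begin{proof}
Being an $A$-module, $E$ is a retract of $A\otimes E$. So the thick tensor
ideal generated by $A$ contains $E$, and it is all of $\cC$ by (c).

By (b) and~\eqref{eq:invariants}, the group $\pi_tR^s$ consists of the
continuous $\mG$-equivariant maps $(\mG/\mu)^{s+1}\to E_t$. The central subgroup
$\mu$ acts trivially on the source, so these maps take values in $E_t^\mu$. By
(a), this group is zero unless $2p-2$ divides $t$. We also see that
$\pi_tR^\bullet$ is the complex of homogeneous continuous cochains of $\mG/\mu$
with coefficients in $E_t^\mu$. The map induced by $A\to E$ on cohomology is the
inflation $H^s_c(\mG/\mu;E_t^\mu)\to H^s_c(\mG;E_t)$. It is an isomorphism
because the order of $\mu$ is prime to $p$.
\end{proof}

\begin{lemma}\label{lem:same-kappa}
The subgroups $\kappa_n$, $\kappa(\cC,E)$, and $\kappa(\cC,A)$ of $\Pic_n$
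coincide.
\end{lemma}
\begin{proof}
By definition, $X$ lies in $\kappa_n$ if and only if $\pi_*(E\otimes X)$ is free
over $E_*$ on a $\mG$-invariant class of degree $0$. Let $x$ be any class of
degree $0$ on which it is free. For $g_0,g_1\in\mG$, the map
$E\otimes E\to E$ in (b) induces a map
\[
\pi_0(E\otimes E\otimes X)\to\pi_0(E\otimes X)
\]
that sends the two cofaces of $x$ to $g_0x$ and $g_1x$. These maps are jointly
injective. Indeed, the source is free over $\pi_0(E\otimes E)$ on the first of
these cofaces, and its multiple by a cochain $f$ is sent to
$f(g_0,g_1)\,g_0x$. Hence the two cofaces agree if and only if $x$ is
$\mG$-invariant. This shows $\kappa_n=\kappa(\cC,E)$.

Base change gives $\kappa(\cC,A)\subset\kappa(\cC,E)$. Conversely, let $x$ be
an invariant $E$-generator. It is $\mu$-invariant, so it lies in
$\pi_0(A\otimes X)$ by~\eqref{eq:invariants}. Taking $\mu$-invariants in the
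isomorphism $E_*\to\pi_*(E\otimes X)$ defined by $x$ shows that
$A\to A\otimes X$ is an equivalence. The two cofaces of $x$ agree in
$\pi_0(A\otimes A\otimes X)$ because this group injects into
$\pi_0(E\otimes E\otimes X)$.
\end{proof}

The descent filtrations and detecting classes in Theorem~\ref{thm:kappa} are
those of Section~\ref{subsec:comparison} for the algebra $E$. We may as well use
$A$. Indeed, by Lemma~\ref{lem:sparse} and~\eqref{eq:layer}, the map $A\to E$
induces equivalences on the totalizations of all Postnikov layers in positive
degrees, both for the rings and for their units. Passing to the limit of the
Postnikov towers, it induces equivalences on $\Tot\tau_{\geq t}$ for all
$t\geq1$.

\subsection{Cohomology in low degrees}
The following known computation (compare~\cite[\S1]{BG}) will verify
hypothesis~(iv) and identify the kernel of the edge homomorphism. We include a
proof for completeness.

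\begin{lemma}\label{lem:low}
We have $H^0(\mG;E_0/p)=\mF_p$ and $H^0(\mG;E_0)=\mZ_p$. The group
$H^1_c(\mG;E_0)$ is torsion free.
\end{lemma}
\begin{proof}
The first statement is clear for $n=1$, so let $n\geq2$. For
$1\leq j\leq n-1$, the ideal $I_j=(p,u_1,\dots,u_{j-1})$ is invariant, and the
class $v_j=u_ju^{1-p^j}$ of degree $2(p^j-1)$ is invariant modulo $I_j$. We
show by descending induction on $j$ that
\begin{equation}\label{eq:claim}
(E_0/I_j)^{S_n}=k\qquad\text{and}\qquad(E_t/I_j)^{S_n}=0\quad\text{for }t<0.
\end{equation}

Let $j=n-1$ and $B=E_0/I_{n-1}=k[[u_{n-1}]]$. Suppose that $f\in B$ is a
nonconstant invariant. Then $B$ is finite over the pointwise fixed subring
$k[[f-f(0)]]$. So $S_n$ acts on $B$ through a finite group, and an open subgroup
$U\subset S_n$ acts trivially. Let $\Gamma_B$ be the reduction of the universal
deformation to $B$. By the definition of the action, every element of $U$ lifts
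to an automorphism of $\Gamma_B$. The image of
$\End(\Gamma_B)\to\mathcal O_n$ therefore contains $1+p^N\mathcal O_n$ for some
$N$, and so it has rank $n^2$ over $\mZ_p$. But $\Gamma_B$ has height $n-1$ over
the fraction field of $B$, so $\End(\Gamma_B)$ has rank at most $(n-1)^2$. This
contradiction proves the first part of~\eqref{eq:claim}. If $f$ is a nonzero
invariant of degree $-2a<0$, then $f^{p^{n-1}-1}v_{n-1}^a$ is a nonzero
invariant of degree $0$ that is divisible by $u_{n-1}$. This is impossible by the
first part.

Now let $j<n-1$, and let $f\in E_t/I_j$ be invariant with $t\leq0$. If $t=0$, we
subtract the constant term. We must show that $f=0$. Otherwise $f=v_j^bf'$ with
$f'$ not divisible by $u_j$. Since $E_*/I_j$ is a domain, $f'$ is invariant. Its
reduction modulo $I_{j+1}$ is a nonzero invariant of degree $t-2b(p^j-1)\leq0$.
By induction, $t=b=0$ and this reduction is a nonzero constant. This contradicts
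the vanishing of the constant term of $f$ and proves~\eqref{eq:claim}.

Taking $j=1$ and passing to Galois invariants gives $H^0(\mG;E_0/p)=\mF_p$.
Since $E_0$ is torsion free, every invariant in $E_0$ is thus the sum of an
integer and $p$ times an invariant. Iterating this gives $H^0(\mG;E_0)=\mZ_p$.
Finally, the first map in the exact sequence
\[
H^0(\mG;E_0)\to H^0(\mG;E_0/p)\to H^1_c(\mG;E_0)\xrightarrow{\ p\ }
H^1_c(\mG;E_0)
\]
is surjective. So the $\mZ_p$-module $H^1_c(\mG;E_0)$ is torsion free.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:kappa}]
We apply Theorem~\ref{thm:descent} to $A=E^{h\mu}$ with $r=p-1$ and $c=2p-2$.
Hypothesis~(i) holds because $\unit$ is $p$-local. Descendability and
hypothesis~(ii) are part of Lemma~\ref{lem:sparse}. Hypothesis~(iii) follows
from that lemma and from (d) in Section~\ref{subsec:E}, since
\[
n^2\leq2p(p-1)=(r+1)c.
\]
As $\unit$ is $p$-complete, it receives a ring map from the $p$-complete sphere.
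So $\pi_0\unit$ surjects onto $H^0(\mG;E_0)=\mZ_p$, which is hypothesis~(iv). In
view of Lemma~\ref{lem:same-kappa}, we obtain an isomorphism
\[
\kappa_n\cong\ker\bigl(\varepsilon\colon\pi_{-1}L_{K(n)}\mS\to
H^1_c(\mG;E_0)\bigr)
\]
that respects the descent filtrations and the detecting classes.

It remains to see that $\ker(\varepsilon)$ is the torsion subgroup. It contains
the torsion subgroup by Lemma~\ref{lem:low}. Conversely, its descent filtration
is finite, and the filtration quotients are subquotients of the groups
$H^{2j+1}_c(\mG;E_{2j})$ with $j>0$. The central element $1+p$ of $\mG$ acts on
$E_{2j}$ by $(1+p)^{-j}$, and it induces the identity on cohomology. So
$H^{2j+1}_c(\mG;E_{2j})$ is annihilated by the nonzero integer $(1+p)^j-1$.
Hence $\ker(\varepsilon)$ is a torsion group.
\end{proof}

\end{document}
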